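\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\s}{\mathfrak s}
\newcommand{\E}{\mathcal E}
\newcommand{\cs}{\operatorname{cs}}
\newcommand{\SF}{\operatorname{sf}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\Tr}{\operatorname{Tr}}

\title{On hyperbolicity and entropy of energy levels}
\author{Claude}
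\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Colin and Honda conjectured that hyperbolic geometry forces certain Reeb flows to have exponentially many periodic orbits. We show that this phenomenon requires no contact structure. Let $H$ be any smooth Hamiltonian on any symplectic $4$-manifold, and consider an interval of compact regular energy levels that are irreducible and are not graph manifolds. We prove that, outside a closed set of energies of measure zero, the flow has positive topological entropy and exponentially many periodic orbits. Irreducibility is not needed when the symplectic form is exact. The statement fails for every graph manifold, and exceptional energies do occur. The proof counts the homology classes that Seiberg--Witten theory forces periodic orbits to represent, on hypersurfaces in large covers.
\end{abstract}
\maketitle

\section{Introduction and main results}

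This paper asks how much of the dynamics of a Hamiltonian system with two degrees of freedom is dictated by the topology of its energy levels. All objects are smooth. Let $(W,\Omega)$ be a symplectic $4$-manifold and $H:W\to\R$ a function. A \emph{family of energy levels} is an open set $U\subset W$ identified with $M\times J$, where $M$ is a closed connected $3$-manifold, $J$ is an open interval and $H(x,e)=e$. Every compact component of a regular level lies in such a family. We write $h(e)$ for the topological entropy of the Hamiltonian flow on $M\times\{e\}$, and $N_L(e)$ for the number of its simple periodic orbits of period at most $L$. We say that $N_L(e)$ \emph{grows exponentially} if $N_L(e)\geq \exp(bL)$ for some $b>0$ and all large $L$.

A closed orientable $3$-manifold is a \emph{graph manifold} if each of its prime summands can be cut along tori into Seifert fibered pieces. By geometrization, the other manifolds are those with a hyperbolic piece. They include all closed hyperbolic manifolds.

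The most studied families of levels are symplectizations, where $\Omega=d(e\alpha)$ for a contact form $\alpha$ on $M$ and $e>0$. Every level then carries the Reeb flow of $\alpha$. In this setting the following was proposed.

\begin{conjecture}[Colin--Honda \cite{CH}]\label{conj}
On a closed hyperbolic $3$-manifold, every non-degenerate Reeb flow of a universally tight contact structure has exponentially many periodic orbits.
\end{conjecture}

Exponential growth was obtained from contact homology for particular contact structures by Colin and Honda \cite{CH} and, on toroidal manifolds with a fibered hyperbolic piece, by Vaugon \cite{Vau}. Alves \cite{Alv} and Alves, Colin and Honda \cite{ACH} obtained positive entropy in similar situations. Colin, Dehornoy and Rechtman \cite{CDR} then proved that every non-degenerate Reeb flow on an irreducible manifold that is not a graph manifold has positive entropy. This implies Conjecture~\ref{conj}. Our main result shows that the underlying principle holds for arbitrary Hamiltonians.

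\begin{theorem}\label{main}
Let $U=M\times J$ be a family of energy levels in a symplectic $4$-manifold, where $M$ is not a graph manifold. Assume that $M$ is irreducible or that $\Omega$ is exact on $U$. Then
\[\{e\in J : h(e)=0\}\]
is a closed subset of $J$ of Lebesgue measure zero. For every other $e\in J$, the flow on $M\times\{e\}$ contains a horseshoe and $N_L(e)$ grows exponentially.
\end{theorem}

There is no genericity, contact type or stability assumption, and nothing is required of $W\setminus U$. In particular the theorem applies to all Hamiltonians on $\R^4$ and on cotangent bundles of surfaces. For a symplectization it gives the result of \cite{CDR} quoted above, without non-degeneracy or irreducibility.

The theorem is sharp in two respects. First, every graph manifold carries a Bott-integrable Reeb flow \cite{GHS}. Such a flow has zero entropy, hence so do all the levels of its symplectization. Second, exceptional levels exist. By a theorem of G.~Kuperberg \cite{Kup}, every closed $3$-manifold carries a nowhere vanishing volume-preserving vector field with finitely many periodic orbits. Its entropy is zero by Theorem~\ref{katok} below, and if the manifold is orientable the field is Hamiltonian on one level of a family. So no argument confined to a single level can prove Theorem~\ref{main}.

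Outside the contact setting, the closest earlier results that we know are of two kinds. Fomenko \cite{Fom} showed that a level with a Bott integral is a graph manifold. Theorem~\ref{main} turns this obstruction to integrability into a proof of chaos. The almost existence theorem of Hofer--Zehnder \cite{HZ} and Struwe \cite{Str} gives one periodic orbit on almost every compact level in $\R^{2n}$. In $\R^4$, Prasad \cite{Pra} finds two, and infinitely many for generic $H$. These results use the ambient manifold and do not give entropy.

\begin{corollary}\label{cor}
Let $M$ be a closed oriented connected irreducible Riemannian $3$-manifold that is not a graph manifold. Let $X$ be a nowhere vanishing divergence-free vector field on $M$.
\begin{enumerate}
\item The field $X+t\curl X$ has positive entropy for almost every small $t$. Thus positive entropy is $C^1$-open and $C^\infty$-dense among nowhere vanishing divergence-free fields.
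\item If $X$ is a steady solution of the Euler equations, then $X$ itself has positive entropy.
\end{enumerate}
\end{corollary}

For Reeb fields, the density of positive entropy is due to Colin, Dehornoy, Hryniewicz and Rechtman \cite{CDHR}.

Theorem~\ref{main} is deduced from an existence theorem for periodic orbits in which the total period is bounded linearly in the volume.

\begin{definition}
A \emph{collar} is a closed connected oriented Riemannian $3$-manifold $(Y,g)$ with a family $(\lambda_s)_{s\in[0,1]}$ of $1$-forms such that $\theta_s=\partial_s\lambda_s$ and $\omega_s=d\lambda_s$ satisfy $\theta_s\wedge\omega_s>0$. \emph{Geometric bounds} for the collar are
\begin{enumerate}
\item positive lower bounds for the injectivity radius and for $*(\theta_s\wedge\omega_s)$;
\item for each $j\geq0$, upper bounds for the $j$-th derivatives of the curvature tensor, of $\theta$ and of $\omega$.
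\end{enumerate}
\end{definition}

No bound is imposed on $\lambda_s$ or on the size of $Y$. The form $ds\wedge\theta_s+\omega_s$ is exact and symplectic on $Y\times[0,1]$, and every exact symplectic form on $Y\times[0,1]$ arises in this way for one orientation of $Y$. Up to sign, the Hamiltonian vector field of $s$ is the field $X_s$ given by $\iota_{X_s}\omega_s=0$ and $\theta_s(X_s)=1$. It assigns a class $\Gamma(\s)\in H_1(Y;\Z)$ to each spin$^c$ structure $\s$ (Section~\ref{sec:energy}). We write $HM(Y,\s)$ for monopole Floer homology over $\Z/2$.

\begin{theorem}\label{orbits}
Let $(Y,g,\lambda)$ be a collar and $\s$ a spin$^c$ structure such that $c_1(\s)$ is not torsion and $HM(Y,\s)\neq0$. There is a measurable function $\ell:[\frac14,\frac34]\to[0,\infty]$ with the following properties.
\begin{enumerate}
\item $\int\ell(s)\,ds\leq C\vol(Y,g)$, where $C$ depends only on the geometric bounds.
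\item If $\ell(s)<\infty$, there are finitely many periodic orbits $\gamma_i$ of $X_s$, with periods $T_i$, and integers $n_i$ such that
\[\Gamma(\s)=\sum n_i[\gamma_i]\qquad\text{and}\qquad \sum|n_i|T_i\leq\ell(s).\]
\end{enumerate}
\end{theorem}

The proof draws on Taubes's proof of the Weinstein conjecture \cite{T1,T2}, whose equations he also considered for volume-preserving fields in \cite{T3}, and on Struwe's monotonicity argument \cite{Str}. What matters here is the uniformity of $C$.

To prove Theorem~\ref{main}, we construct hypersurfaces $Y$ in covers of $U$, with volume comparable to a large number $d$ and with uniform geometric bounds. Outside a small part, $Y$ covers two levels of $H$. The hyperbolic volume of $M$, through $L^2$-torsion, provides $\exp(vd-o(d))$ spin$^c$ structures to which Theorem~\ref{orbits} applies, for some $v>0$. If both levels had zero entropy, periodic orbits of total period $O(d)$ could represent only $\exp(o(d))$ of the corresponding classes.

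Our method leaves two questions open.

\begin{question}
Does Theorem~\ref{main} hold when $M$ is reducible and $\Omega$ is not exact?
\end{question}

\begin{question}
Can the exceptional set in Theorem~\ref{main} be uncountable?
\end{question}

Section~\ref{sec:floer} reviews monopole Floer homology and its action filtration. Section~\ref{sec:estimates} contains the uniform estimates, and Theorem~\ref{orbits} is proved in Section~\ref{sec:orbits}. Section~\ref{sec:topology} produces manifolds with many non-zero Seiberg--Witten invariants. Theorem~\ref{main} and Corollary~\ref{cor} are proved in Section~\ref{sec:entropy}.

\section{Monopole Floer homology}\label{sec:floer}

Our reference is the book of Kronheimer and Mrowka \cite{KM}. The case we need is summarized in \cite[Section 1]{T2}. Constants in this section may depend on $Y$.

\subsection{The Seiberg--Witten equations}

Let $(Y,g)$ be a closed connected oriented Riemannian $3$-manifold and $\s$ a spin$^c$ structure with spinor bundle $\mathbb S$. We normalize Clifford multiplication by real $1$-forms to be Hermitian, with
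\[\sigma(a)\sigma(b)=\langle a,b\rangle+i\sigma(*(a\wedge b)).\]
A spinor $\Phi$ defines a $1$-form $q(\Phi)$ by $\langle q(\Phi),a\rangle=\langle\sigma(a)\Phi,\Phi\rangle$. One has $|q(\Phi)|=|\Phi|^2$ and $\sigma(q(\Phi))\Phi=|\Phi|^2\Phi$.

For a spin$^c$ connection $A$, with covariant derivative $\nabla$, the Dirac operator is $D_A=i\sum\sigma(e^j)\nabla_{e_j}$. Let $F_A$ be $i/2$ times the curvature of $\det\mathbb S$. This is a real $2$-form representing $\pi c_1(\s)$. We write $A+a$ for the connection $\nabla-ia$, so that $F_{A+a}=F_A+da$ and $D_{A+a}=D_A+\sigma(a)$. The Weitzenb\"ock formula is
\begin{equation}\label{weitz}
D_A^2=\nabla^*\nabla-\sigma(*F_A)+\tfrac14\mathrm{scal}.
\end{equation}

Fix a reference connection $A_0$ and set $\cs(A_0+a)=\int a\wedge(F_{A_0}+\frac12da)$. For a $1$-form $\mu$, consider the functional
\[\mathcal L_\mu(A,\Phi)=\cs(A)-\int_Y\mu\wedge F_A+\frac12\int_Y\langle D_A\Phi,\Phi\rangle.\]
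Its critical points are the solutions of
\begin{equation}\label{SW}
F_A=d\mu-\tfrac12*q(\Phi),\qquad D_A\Phi=0.
\end{equation}
They form a compact set modulo gauge. Until the end of Section~\ref{sec:orbits}, $c_1(\s)$ is not torsion. Then $\Phi\not\equiv0$ for every solution.

\begin{fact}\label{conformal}
The substitution $(g,\Phi)\mapsto(e^{2f}g,e^{-f}\Phi)$, with the connection on $\det\mathbb S$ unchanged, preserves the equation $D_A\Phi=0$ and the $2$-form $*q(\Phi)$. Hence it preserves \eqref{SW}.
\end{fact}

The \emph{extended Hessian} at $x=(A,\Phi)$ acts on $(\Lambda^1\oplus\Lambda^0)\oplus\mathbb S$ by
\[\mathcal H_x=\begin{pmatrix}\mathcal B&\mathfrak m^*\\ \mathfrak m&D_A\end{pmatrix},\qquad
\begin{aligned}\mathcal B(b,f)&=(*db+df,\,d^*b),\\ \mathfrak m(b,f)&=(\sigma(b)+if)\Phi.\end{aligned}\]
Let $\SF(x)$ be the spectral flow of real operators from $\mathcal H_{(A_0,0)}$ to $\mathcal H_x$, where zero counts as a positive eigenvalue. At a solution $x$, the kernel of $\mathcal H_x$ consists of the triples $(b,0,\zeta)$ that solve the linearization of \eqref{SW} and are orthogonal to the gauge orbit. We call $\mu$ \emph{non-degenerate} if this kernel vanishes for every solution.

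\begin{lemma}\label{generic}
Let $(\mu_p)$ be a smooth finite-dimensional family of $1$-forms. There are arbitrarily $C^1$-small forms $\mu_0$ such that $\mu_p+\mu_0$ is non-degenerate for almost every $p$.
\end{lemma}

\begin{proof}
By the Sard--Smale theorem it suffices to show that the equations are transverse when $\mu$ is allowed to vary. This means that an element $(b,0,\zeta)$ of $\ker\mathcal H_x$ with $db=0$ must vanish. Where $\Phi\neq0$, the first linearized equation gives $\zeta=if\Phi$ with $f$ real, and the second gives $b=df$. The zero set of $\Phi$ has Hausdorff dimension at most one \cite{Bar}. So its complement is connected and every loop can be pushed into it. Hence $b$ is exact and $f$ extends smoothly. Thus $(b,\zeta)$ is both tangent and orthogonal to the gauge orbit.
\end{proof}

\subsection{The Floer complex}

A gauge transformation $u:Y\to S^1$ changes both $\SF$ and $\mathcal L_\mu$ by fixed non-zero multiples of $[u]\cup c_1(\s)$. For non-degenerate $\mu$, let $C_k(\mu)$ be the $\Z/2$-vector space generated by the solutions with $\SF=k$, modulo the gauge transformations that preserve $\SF$. It is finite-dimensional and $\mathcal L_\mu$ is well defined on its generators.

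The differential counts downward gradient trajectories, after an arbitrarily small tame perturbation vanishing near the solutions \cite[Theorem 15.1.1]{KM}. The homology is periodic in $k$, and its sum over one period is $HM(Y,\s)$. Continuation maps preserve $k$ and give canonical isomorphisms between the homologies for different $\mu$ and different perturbations \cite[Section 23]{KM}. If $b_1(Y)\geq2$, the Euler characteristic of $HM(Y,\s)$ is, up to sign, the Seiberg--Witten invariant $SW(Y,\s)$.

\subsection{Action filtration}

The following min-max construction is that of \cite[Section 2]{T2}, with $\mu$ as a free parameter.

\begin{proposition}\label{minmax}
Assume $HM(Y,\s)\neq0$. There are an integer $k_0$ and a function $c$ on the space of $1$-forms, locally Lipschitz for the $C^1$ norm, with the following property. If $\mu$ is non-degenerate, then $c(\mu)=\mathcal L_\mu(x)$ for some solution $x$ of \eqref{SW} with $\SF(x)=k_0$.
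\end{proposition}

\begin{proof}
Fix a non-zero homology class in some degree $k_0$. For non-degenerate $\mu$ and an admissible perturbation $\mathfrak q$, take the largest value of $\mathcal L_\mu$ on the generators of a cycle. Let $c(\mu,\mathfrak q)$ be the minimum of this number over the cycles in the class.

Let $\mu$ vary in a $C^1$-bounded set. The gradient of $\mathcal L_\mu$ is $(\xi,D_A\Phi)$, where $\xi=*F_A-*d\mu+\frac12q(\Phi)$. By \eqref{weitz}, in $L^2$ norms,
\[\|D_A\Phi\|^2\geq\tfrac12\|q(\Phi)\|^2-(\|\xi\|+C)\|q(\Phi)\|.\]
Therefore every configuration satisfies
\begin{equation}\label{coercive}
\|q(\Phi)\|+\|F_A\|\leq C(1+\|\nabla\mathcal L_\mu\|).
\end{equation}
Let $\mu(t)$ go from $\mu$ to $\mu'$ along a segment during $t\in[0,1]$. Along a solution of $\dot z=-\nabla\mathcal L_{\mu(t)}(z)$, the function $\mathcal L_{\mu(t)}(z(t))$ is non-increasing outside $[0,1]$. On $[0,1]$ its derivative is at most
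\[-\|\nabla\mathcal L_{\mu(t)}\|^2+C\|\mu-\mu'\|\,(1+\|\nabla\mathcal L_{\mu(t)}\|)\leq C'\|\mu-\mu'\|.\]
A small tame perturbation changes the functional by at most $\varepsilon(1+\|\Phi\|^2)$ and its gradient by at most $\varepsilon(1+\|\Phi\|)$, with $\varepsilon$ small. By \eqref{coercive} it adds to this estimate an error that tends to zero with $\varepsilon$. The continuation map therefore gives
\[c(\mu',\mathfrak q')\leq c(\mu,\mathfrak q)+C'\|\mu-\mu'\|+o(1)\qquad\text{as }\mathfrak q,\mathfrak q'\to0.\]
Taking $\mu'=\mu$ shows that $c(\mu,\mathfrak q)$ has a limit $c(\mu)$. This limit is one of the finitely many critical values in degree $k_0$. The function $c$ is Lipschitz on bounded sets, and it extends to all $\mu$ by density.
\end{proof}

\section{Estimates in bounded geometry}\label{sec:estimates}

In this section and the next, $(Y,g,\lambda)$ is a collar and $V=\vol(Y,g)$. The letter $C$ and the symbol $O$ stand for constants that depend only on the geometric bounds. In particular they are independent of $V$ and of $\s$.

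\subsection{Energy of solutions}\label{sec:energy}

Fix $s$ and work with the conformal metric $g_s=|\omega_s|_g\,g$. It has bounded geometry, and for this metric $\nu=*\omega_s$ is a coclosed unit $1$-form whose dual vector field is a positive multiple of $X_s$. Let $p_\pm$ be the projections onto the $\pm1$ eigenspaces of $\sigma(\nu)$, and let $E$ be the image of $p_+$. We define $\Gamma(\s)$ as the Poincar\'e dual of $c_1(E)$. It does not depend on $s$. If $\s+y$ denotes the twist of $\s$ by the line bundle dual to $y\in H_1(Y;\Z)$, then
\begin{equation}\label{twist}
\Gamma(\s+y)=\Gamma(\s)+y.
\end{equation}

Let $r\geq1$ and $\mu=r\lambda_s+\mu_0$ with $\|\mu_0\|_{C^1}\leq1$. Transfer a solution of \eqref{SW} to the metric $g_s$ by Fact~\ref{conformal}, and write $\Phi=\sqrt{2r}\,\psi$. We obtain Taubes's equations
\begin{equation}\label{taubes}
*F_A=r(\nu-q(\psi))+*d\mu_0,\qquad D_A\psi=0.
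\end{equation}
Set $\alpha=p_+\psi$ and $\beta=p_-\psi$. The \emph{energy} of the solution is
\[\E=V+r\int_Y\big|1-|\alpha|^2\big|.\]
The next lemma is an integral form of the a priori estimates of \cite{T1}.

\begin{lemma}\label{apriori}
Every solution of \eqref{taubes} satisfies the following.
\begin{enumerate}
\item $|\psi|^2\leq1+C/r$, $|F_A|\leq Cr$ and $\E\leq CrV$.
\item $\int\big(|\nabla\psi|^2+r|\nabla\beta|^2+r^2|\beta|^2\big)\leq C\E$.
\item $*F_A=r(1-|\alpha|^2)\nu+w$ with $\int|w|^2\leq C\E$.
\item $\int|F_A|\leq C\E$ and $\int\theta_s\wedge F_A\geq\E/C-CV$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{weitz},
\begin{equation}\label{second}
\nabla^*\nabla\psi+r|\psi|^2\psi-r(\alpha-\beta)=O(|\psi|).
\end{equation}
The maximum principle gives the bound on $\psi$, and (1) follows. Pairing \eqref{second} with $\psi$ gives
\[\int|\nabla\psi|^2\leq r\int|\alpha|^2(1-|\alpha|^2)+CV\leq C\E.\]
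The derivatives of $p_\pm$ are bounded and independent of $A$, so $|p_-\nabla^*\nabla\alpha|\leq C(|\nabla\psi|+1)$. Pairing \eqref{second} with $\beta$ then gives
\[\int\big(|\nabla\beta|^2+r|\beta|^2\big)\leq C\int(|\nabla\psi|+1)|\beta|\leq\frac r2\int|\beta|^2+\frac{C\E}r.\]
This proves (2). Since $|w|\leq C(r|\beta|+1)$, it also proves (3). For (4), use $\int|w|\leq C\sqrt{V\E}$ and $\langle\theta_s,\nu\rangle\geq1/C$, together with the inequality $r(1-|\alpha|^2)\geq r|1-|\alpha|^2|-C$ given by (1).
\end{proof}

\subsection{Spectral flow of Dirac operators}

The two lemmas of this subsection hold for any closed oriented Riemannian $3$-manifold of volume $V$. Their constants depend only on bounds for the injectivity radius, the curvature and its derivatives.

The first is the Cwikel--Lieb--Rozenblum inequality. We include a proof by Rumin's method (see \cite{Fra}) to show that the constant is uniform.

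\begin{lemma}\label{CLR}
Consider a Euclidean vector bundle of rank at most $8$ with any metric connection, and a function $w\geq0$. A vector space of sections on which $\int(|\nabla\xi|^2+|\xi|^2)\leq\int w|\xi|^2$ has dimension at most $C\int w^{3/2}$.
\end{lemma}

\begin{proof}
Let $P=\nabla^*\nabla+1$, with spectral projections $\mathsf P_t$ onto $[0,t]$. By Kato's inequality, the kernel of $e^{-\tau P}$ is dominated by the scalar one, hence by $C\tau^{-3/2}$ for all $\tau>0$. So on the diagonal the kernel of $\mathsf P_t$ is at most $Ct^{3/2}$, and that of $P^{-1}\mathsf P_t$ is at most $Ct^{1/2}$.

Let $\xi_1,\dots,\xi_n$ be sections in the given space, orthonormal for $\int\langle P\cdot,\cdot\rangle$, and set $\varrho=\sum|\xi_i|^2$. Bessel's inequality gives $\sum|\mathsf P_t\xi_i|^2\leq Ct^{1/2}$ pointwise. Hence
\[n=\int_0^\infty\sum_i\|(1-\mathsf P_t)\xi_i\|^2dt\geq\int_Y\int_0^\infty(\varrho^{1/2}-Ct^{1/4})_+^2\,dt\geq\frac1C\int_Y\varrho^3.\]
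Thus $n\leq\int w\varrho\leq C\|w\|_{L^{3/2}}\,n^{1/3}$.
\end{proof}

\begin{lemma}\label{dirac}
There is a universal constant $\kappa\neq0$ such that, for any two spin$^c$ connections $A_0$ and $A_1$,
\[\big|\SF(D_{A_0},D_{A_1})-\kappa\big(\cs(A_1)-\cs(A_0)\big)\big|\leq CV+C\int_Y G^{5/3},\]
where $G=|F_{A_0}|+|F_{A_1}|$.
\end{lemma}

\begin{proof}
Denote the left-hand side by $\Delta$.

\emph{Step 1. If both curvatures are bounded with all their derivatives, then $\Delta\leq CV$.} By the Atiyah--Patodi--Singer theorem \cite{APS}, which fixes $\kappa$, it suffices to bound $|\eta(D)|$ and $\dim\ker D$ by $CV$ for $D=D_{A_i}$. This is the estimate of Cheeger and Gromov \cite{CG}, proved for Dirac operators in \cite{Ram}. We recall the argument. In the formula
\[\eta(D)=\pi^{-1/2}\int_0^\infty t^{-1/2}\Tr(De^{-tD^2})\,dt,\]
the pointwise trace is $O(t^{1/2})$ for $t\leq1$ by \cite{BF}, uniformly since heat asymptotics are local. The contribution of $t\geq1$ and the dimension of the kernel are at most $\Tr e^{-D^2}\leq CV$.

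\emph{Step 2. If $G$ is bounded in $L^{5/3}$ on unit balls, then $\Delta\leq CV$.} Let $A$ be $A_0$ or $A_1$, and let $\square$ be the Hodge Laplacian. Set
\[a=\int_0^1d^*e^{-t\square}F_A\,dt,\qquad A'=A-a.\]
Then $F_{A'}=e^{-\square}F_A$. By the Gaussian bounds for the heat kernel, $F_{A'}$ is bounded with all its derivatives, and the operator $F_A\mapsto a$ has kernel at most $C\delta^{-2}e^{-\delta^2/C}$ at distance $\delta$. By Young's inequality, $a$ is bounded in $L^{7/2}$ on unit balls. H\"older's inequality gives
\[|\cs(A)-\cs(A')|=\tfrac12\Big|\int a\wedge(F_A+F_{A'})\Big|\leq CV.\]
Since $7/2>3$, the inequalities of H\"older, Kato and Sobolev on unit balls, together with \eqref{weitz}, give a constant $C_0$ such that
\[\|\sigma(a)\zeta\|\leq\tfrac12\|D_{A'}\zeta\|+C_0\|\zeta\|.\]
The spectral projection $\mathsf P$ of $D_{A'}$ onto $[-4C_0,4C_0]$ has rank at most $CV$, by the bound on the heat trace. The operator $D'=D_{A'}+8C_0\mathsf P$ is invertible and satisfies $\|\sigma(a)\zeta\|\leq\frac34\|D'\zeta\|$. So $D'+t\sigma(a)$ is invertible for all $t\in[0,1]$. Removing the finite rank term gives $|\SF(D_{A'},D_A)|\leq CV$. Now apply Step 1 to $A_0'$ and $A_1'$.

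\emph{Step 3. The general case.} The quantity $\Delta$ is conformally invariant, because $\dim\ker D_{A_i}$ is. We rescale the metric so that Step 2 applies.

Fix a constant $\rho_0>0$ smaller than the bound on the injectivity radius. Let $\rho(x)$ be the largest $\rho\leq\rho_0$ such that $\rho^{1/3}\int_{B(x,\rho)}G^{5/3}\leq1$. This function is positive and $1$-Lipschitz. Whitney's regularization gives a smooth function $\tilde\rho$, comparable to $\rho$, with $|\nabla^j\tilde\rho|\leq C_j\rho^{1-j}$. The metric $g'=\tilde\rho^{-2}g$ has bounded geometry. The inequality defining $\rho$ is scale invariant, so the hypothesis of Step 2 holds for $g'$. Hence
\[\Delta\leq C\vol(Y,g')\leq C\int_Y\rho^{-3}.\]
If $\rho(x)<\rho_0$, then
\[\rho(x)^{-3}=\rho(x)^{-8/3}\int_{B(x,\rho(x))}G^{5/3}\leq\int_{B(x,\rho_0)}\operatorname{dist}(x,y)^{-8/3}G(y)^{5/3}\,dy.\]
Since $8/3<3$, integration in $x$ gives $\int\rho^{-3}\leq CV+C\int G^{5/3}$.
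\end{proof}

\subsection{Spectral flow of solutions}

For contact forms, Taubes \cite[Proposition 1.9]{T2} bounds the quantity below by $r^{2/3}\E^{4/3}$ times a power of $\log r$, with a constant depending on the manifold. We need a bound that is linear in $\E$ and uniform.

\begin{proposition}\label{index}
Assume $|F_{A_0}|\leq C$. Every solution $x=(A,\Phi)$ of \eqref{SW} with $\mu=r\lambda_s+\mu_0$ satisfies
\[|\SF(x)-\kappa\cs(A)|\leq Cr^{2/3}\E.\]
\end{proposition}

\begin{proof}
Along a conformal path from $g$ to $g_s$, the kernels of $\mathcal H_{(A_0,0)}$ and $\mathcal H_x$ have constant dimension, by Fact~\ref{conformal} and Hodge theory. So we may compute $\SF(x)$ with $g_s$. Follow a path from $(A_0,0)$ to $(A,0)$, and then the path $(A,\tau\psi)$ for $0\leq\tau\leq\sqrt{2r}$. By Lemmas~\ref{apriori} and~\ref{dirac}, the first part contributes $\kappa\cs(A)+O(r^{2/3}\E)$.

Let $\mathcal H_\tau$ be the extended Hessian at $(A,\tau\psi)$. The Clifford relations give $\mathfrak m^*\mathfrak m=\tau^2|\psi|^2$, $\mathfrak m\mathfrak m^*=\tau^2|\psi|^2$ and
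\[(D_A\mathfrak m+\mathfrak m\mathcal B)(b,f)=i\tau\sum_j\sigma(e^j)(\sigma(b)+if)\nabla_{e_j}\psi.\]
Moreover $\mathcal B^2$ is the Hodge Laplacian. Hence
\[\mathcal H_\tau^2=\nabla^*\nabla+\tau^2|\psi|^2+O(1+|F_A|+\tau|\nabla\psi|).\]
For $\tau\geq1$, let $n(\tau)$ be the number of eigenvalues of $\mathcal H_\tau$ in $[-\tau/2,\tau/2]$. Lemma~\ref{CLR} applies to the sum of the corresponding eigenspaces with
\[w=C+C|F_A|+\big(C\tau|\nabla\psi|-\tau^2/4\big)_++\tau^2\,\mathbf 1_{\{|\psi|^2<1/2\}}.\]
The third term, raised to the power $3/2$, is at most $C\tau|\nabla\psi|^2$. The set $\{|\psi|^2<1/2\}$ has volume at most $2\E/r$. So Lemma~\ref{apriori} gives $n(\tau)\leq C\sqrt r\,\E$.

Since $\|\partial_\tau\mathcal H_\tau\|\leq C$, the spectral flow over $[\tau,(1+\varepsilon)\tau]$ is at most $n(\tau)$ in absolute value, for a uniform $\varepsilon>0$. In the same way, the spectral flow over $[0,1]$ is bounded by the number of eigenvalues of $\mathcal H_0$ in $[-C,C]$, which is at most $C\sqrt r\,\E$. So the second part of the path contributes at most $C(1+\log r)\sqrt r\,\E\leq Cr^{2/3}\E$.
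\end{proof}

\section{Periodic orbits on almost every level}\label{sec:orbits}

\subsection{Solutions of bounded energy}

We use the following compactness theorem.

\begin{theorem}[Parise--Pigati--Stern {\cite[Theorem 1.2(i)]{PPS}}]\label{PPS}
Let $E$ be a Hermitian line bundle over a closed oriented Riemannian $3$-manifold, and let $r_n\to\infty$. Let $u_n$ be sections with $|u_n|\leq1$, and let $\nabla_n$ be unitary connections with real curvature forms $F_n$. Assume
\[\int\Big(|\nabla_nu_n|^2+\frac1{r_n}|F_n|^2+\frac{r_n}4(1-|u_n|^2)^2\Big)\leq\Lambda.\]
Then a subsequence of the $2$-forms
\[J_n(v,v')=2\operatorname{Re}\langle i\nabla_{n,v}u_n,\nabla_{n,v'}u_n\rangle+(1-|u_n|^2)F_n(v,v')\]
converges as currents to $2\pi\Gamma$, where $\Gamma$ is an integral $1$-cycle of mass at most $\Lambda/2\pi$ that is Poincar\'e dual to the integral class $c_1(E)$.
\end{theorem}

\begin{lemma}\label{limit}
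Fix $s$. Assume that \eqref{taubes} has solutions of energy at most $\Lambda$ for a sequence $r\to\infty$. Then $\Gamma(\s)=\sum n_i[\gamma_i]$ for finitely many periodic orbits of $X_s$ with $\sum|n_i|T_i\leq C\Lambda$.
\end{lemma}

\begin{proof}
Identify $\nu$ with a divergence-free vector field. The operators $p_+D_A$ and $ip_+\nabla_\nu$ on sections of $E$ are symmetric and have the same symbol. So their difference is a real function $f$. It is independent of $A$ and bounded in $C^1$. The unitary connection $\nabla^E=p_+\nabla-if\nu$ has curvature $F^E=F_A+O(1)$, and the Dirac equation gives $i\nabla^E_\nu\alpha=-p_+D_A\beta$.

Let $u=(1+C/r)^{-1/2}\alpha$, so that $|u|\leq1$. Lemma~\ref{apriori} gives, in $L^2$ norms,
\begin{gather*}
\|\nabla^Eu\|^2+r^{-1}\|F^E\|^2+r\|1-|u|^2\|^2\leq C\Lambda,\\
r\|\nabla^E_\nu u\|^2+\|\iota_\nu F^E\|^2\leq C\Lambda.
\end{gather*}
So Theorem~\ref{PPS} applies, and $\|\iota_\nu J_n\|_{L^1}\leq C\Lambda r_n^{-1/2}$. The limit cycle therefore annihilates every $1$-form that vanishes on $X_s$. In other words it is almost everywhere tangent to $X_s$.

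An integral $1$-cycle is a sum of simple closed Lipschitz curves whose lengths add up to its mass \cite[4.2.25]{Fed}. Here each curve is tangent to $X_s$, so it is a periodic orbit traversed in one direction or the other. There are finitely many since periods are bounded below. Finally, length and period are comparable.
\end{proof}

\subsection{Monotonicity}

\begin{proof}[Proof of Theorem~\ref{orbits}]
By Lemma~\ref{generic}, choose $\mu_0$ with $\|\mu_0\|_{C^1}\leq1$ so that $r\lambda_s+\mu_0$ is non-degenerate for almost every $(r,s)\in[1,\infty)\times[0,1]$. As $HM(Y,\s)\neq0$, there is a solution with $r\leq2$. We take its connection as the reference connection $A_0$. Then $|F_{A_0}|\leq C$ by Lemma~\ref{apriori}.

Let $k_0$ and $c$ be given by Proposition~\ref{minmax}. For a large constant $C_1$, consider the locally Lipschitz function
\[u(r,s)=\frac1r\Big(\frac{k_0}\kappa-c(r\lambda_s+\mu_0)\Big)+C_1Vs.\]
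Near a non-degenerate parameter, the generators of $C_{k_0}$ form finitely many smooth branches, and at each parameter $c$ is the critical value of one of them. At almost every parameter it also has the same differential as such a critical value. So for almost every $(r,s)$ there is a solution $(A,\Phi)$ with $\SF=k_0$ such that
\[\partial_su=\int\theta_s\wedge F_A+C_1V,\qquad
\partial_ru=\frac1{r^2}\Big(\cs(A)-\frac{k_0}\kappa-\int\mu_0\wedge F_A\Big).\]
Note that $\lambda_s$ does not appear in these formulas. Lemma~\ref{apriori} and Proposition~\ref{index} give
\begin{equation}\label{HJ}
\E/C\leq\partial_su\leq CrV,\qquad|\partial_ru|\leq C_2\,r^{-4/3}\,\partial_su,
\end{equation}
where $\E$ is the energy of this solution and $C_2\geq1$ is a uniform constant.

Set $\delta(r)=3C_2r^{-1/3}$ and define $r_0$ by $\delta(r_0)=\frac14$. By \eqref{HJ}, for $r\geq r_0$ the function $u(r,s+\delta(r))$ is non-increasing in $r$, and $u(r,s-\delta(r))$ is non-decreasing in $r$. This holds for almost every $s\in[\frac14,\frac34]$ by Fubini's theorem, and then for all such $s$ by continuity. Since $u$ increases with $s$, for all $r\geq r_0$ we get
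\[\int_{1/4}^{3/4}\partial_su(r,s)\,ds\leq u(r_0,1)-u(r_0,0)\leq Cr_0V.\]

Choose $r_n\to\infty$ such that \eqref{HJ} holds at $(r_n,s)$ for all $n$ and all $s$ outside a null set. Put $\ell=\infty$ on this null set, and $\ell(s)=C_3\liminf_n\partial_su(r_n,s)$ elsewhere. Fatou's lemma gives (1). For a suitable uniform $C_3$, \eqref{HJ} and Lemma~\ref{limit} give (2).
\end{proof}

\section{Growth of homology in finite covers}\label{sec:topology}

\subsection{Large minors of the monodromy}\label{sec:minors}

Let $\phi$ be an orientation-preserving diffeomorphism of a closed connected oriented surface $S$. Assume that the mapping torus
\[M=S\times\R/(x,t)\sim(\phi(x),t+1)\]
is not a graph manifold. Let $6\pi v>0$ be the total volume of its hyperbolic pieces. The hyperbolic geometry enters through the following theorem.

\begin{theorem}[L\"uck--Schick \cite{LS}, see {\cite[Chapter 4]{Luck}}]\label{L2}
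The universal cover of a closed orientable aspherical $3$-manifold is $L^2$-acyclic. Its $L^2$-torsion is $-1/6\pi$ times the total volume of the hyperbolic pieces.
\end{theorem}

After an isotopy, $\phi$ fixes two points $p$ and $p'$. Choose a cell structure on $S$ with one vertex $p$ and one face, containing $p'$ in its interior. Let $\Pi=\pi_1(S,p)$, and let $\Pi_j$ be the intersection of its subgroups of index at most $j$. These subgroups are characteristic and have trivial intersection. Let $S_j\to S$ be the corresponding cover, $m=m_j$ its degree, and $\phi_j$ the lift of $\phi$ fixing the base point.

\begin{proposition}\label{minors}
There is a constant $C$ with the following property. For every $k\geq1$ and every $j$ large enough in terms of $k$, the $1$-skeleton of $S_j$ has connected subgraphs $G_0$ and $G_1$, containing all vertices, such that
\begin{enumerate}
\item $b_1(G_0)+b_1(G_1)=b_1(S_j)$;
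\item the quotient $Q$ of $H_1(S_j;\Z)$ by the images of $H_1(G_0;\Z)$ and $H_1(\phi_j^kG_1;\Z)$ is finite, of order at least $e^{(kv-C)m}$.
\end{enumerate}
\end{proposition}

Liu \cite{Liu} proved that some finite lift of $\phi$ has a homological eigenvalue outside the unit circle. We need a rate proportional to $m$, and we obtain it by working with singular values in place of eigenvalues. This avoids the problem of approximating Fuglede--Kadison determinants, much as approximate solutions do in the work of Hayes \cite{Hay}.

\begin{proof}
Constants $C$ are independent of $j$ and $k$. For a matrix $T$ with singular values $s_i$, set
\[\Lambda(T)=\prod\max(1,s_i).\]
This is the norm of $T$ on the exterior algebra, so it is submultiplicative. If $T$ has at most $n$ rows and $n$ columns, then $\Lambda(T)$ is at most $2^n$ times the largest absolute value of a minor, the empty minor being $1$. If $T$ has integer entries, the product of its non-zero singular values is at least $1$, so its pseudo-inverse satisfies $\Lambda(T^+)\leq\Lambda(T)$. For a square matrix we also set
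\[D_\delta(T)=\prod(s_i+\delta)=\max_{\|T'\|\leq\delta}|\det(T+T')|.\]

\emph{Step 1. A regularized determinant.} The $1$-skeleton of $S$ is a deformation retract of $S\setminus\{p'\}$. Use this to choose a cellular approximation of $\phi^k$ that sends the relator to a conjugate of itself. Its lift to $S_j$ induces a chain map $(f_0,f_1,f_2)$. Here $f_0$ and $f_2$ are permutation matrices, and $\|f_1\|$ is bounded in terms of $k$ only.

The chain complex of the universal cover of the mapping torus of $\phi^k$ is the cone of a chain map $(1-B_0,1-B_1,1-B_2)$ over $\Z[\Pi\rtimes_{\phi^k}\Z]$. Here $B_0$ and $B_2$ are group elements of infinite order. So $1-B_0$ and $1-B_2$ are injective on $\ell^2$, with Fuglede--Kadison determinant $1$. By Theorem~\ref{L2} and the additivity of $L^2$-torsion, $1-B_1$ is injective with determinant $e^{kv}$.

For $|z|=1$, let $\Pi\rtimes_{\phi^k}\Z$ act on $\ell^2(\Pi/\Pi_j)$, the generator of $\Z$ acting by $z$ times the permutation induced by $\phi^k$. In this representation $B_1$ becomes $zf_1$. Divide the character by $m$ and average it over $z$. The result is the indicator function of $\Pi_j$, which converges to that of the identity. By polynomial approximation of $\log(\sqrt x+\delta)$, for each $\delta>0$,
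\[\lim_{j\to\infty}\frac1m\int_{|z|=1}\log D_\delta(1-zf_1)\,\frac{|dz|}{2\pi}=\operatorname{tr}\log(|1-B_1|+\delta)\geq kv,\]
where $\operatorname{tr}$ is the von Neumann trace. So for $j$ large in terms of $k$ and $\delta$, there is a unit $z$ with
\begin{equation}\label{regdet}
D_\delta(1-zf_1)\geq e^{(kv-1)m}.
\end{equation}

\emph{Step 2. Passing to homology.} Split the cellular $1$-chains of $S_j$ orthogonally as $\operatorname{im}\partial_2\oplus\mathcal K\oplus(\ker\partial_1)^\perp$. The map $f_1$ is block upper triangular. Its first and last diagonal blocks are $\partial_2f_2\partial_2^+$ and $\partial_1^+f_0\partial_1$, and both satisfy $\Lambda\leq C^m$. Call the middle block $T$.

Conjugate by $\operatorname{diag}(\varepsilon^2,\varepsilon,1)$, where $\varepsilon\leq1$ depends only on $k$ and makes the off-diagonal part of $f_1$ of norm at most $1$. A matrix of norm at most $\delta=\varepsilon^2$ becomes one of norm at most $1$. Therefore $D_\delta(1-zf_1)$ is at most the value of $D_3$ on the block diagonal part of $f_1$, which is at most $C^m\Lambda(T)$. By \eqref{regdet}, $\Lambda(T)\geq e^{(kv-C)m}$.

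\emph{Step 3. Choosing the graphs.} Choose a spanning tree $\mathcal T$ of the $1$-skeleton of $S_j$, and a spanning tree $\mathcal T^*$ of the dual graph disjoint from $\mathcal T$. There remain $n=b_1(S_j)$ edges $e_1,\dots,e_n$ that neither lie in $\mathcal T$ nor cross $\mathcal T^*$. Let $z_i$ be the cycle in $\mathcal T\cup e_i$. Let $w_i$ be the cocycle given by intersection with the cycle in $\mathcal T^*\cup e_i^*$. With suitable orientations $w_i(z_l)=\delta_{il}$, so the $z_i$ form a basis of $H_1(S_j;\Z)$. Let $P$ be the matrix of $\phi_j^k$ in this basis.

Let $\mathsf Z$ be the matrix with columns $z_i$ and $\mathsf W$ the matrix with rows $w_i$. These are fundamental cycle matrices of graphs, so all their minors are $0$ or $\pm1$. The block $T$ is the compression of $\mathsf ZP\mathsf W$ to $\mathcal K$. Hence $\Lambda(T)\leq C^m\Lambda(P)$. So $P$ has a minor of absolute value at least $e^{(kv-C)m}$, with rows $I_0$ and columns $I_1$, say. Set
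\[G_0=\mathcal T\cup\{e_i:i\notin I_0\},\qquad G_1=\mathcal T\cup\{e_i:i\in I_1\}.\]
The corresponding square submatrix of $P$ is a presentation matrix of $Q$.
\end{proof}

\subsection{Doubles of graph exteriors}

\begin{theorem}[Meng--Taubes \cite{MT}, Turaev \cite{Tur1,Tur2}]\label{turaev}
Let $Y$ be a closed connected oriented $3$-manifold with $b_1(Y)\geq2$, and let $\s_0$ be a spin$^c$ structure. Let $\tau\in\Z[H_1(Y;\Z)]$ be the maximal abelian torsion, for a fixed choice of lifts of cells. Up to translation, the support of $\tau$ is $\{y:SW(Y,\s_0+y)\neq0\}$.

Moreover, let $\varphi$ be a ring homomorphism from $\Z[H_1(Y;\Z)]$ to a field of characteristic zero that is non-trivial on $H_1(Y;\Z)$. Then $\varphi(\tau)$ is the Reidemeister torsion twisted by $\varphi$, taken to be zero if the twisted complex is not acyclic.
\end{theorem}

Let $\mathsf H$ be a handlebody of positive genus. Let $G$ be a connected graph in its interior such that $H_1(G;\Z)\to H_1(\mathsf H;\Z)$ is injective with finite cokernel $Q$. Let $\mathsf X$ be the complement of an open regular neighborhood of $G$, and let $Y$ be the double of $\mathsf X$. Folding $Y$ onto $\mathsf X$ defines a surjection $\varpi:H_1(Y;\Z)\to Q$. The next proposition is a closed version of a computation of sutured torsion by Friedl, Juh\'asz and Rasmussen \cite{FJR}.

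\begin{proposition}\label{double}
The map $\varpi$ sends $\{y:SW(Y,\s_0+y)\neq0\}$ onto $Q$.
\end{proposition}

\begin{proof}
Let $R\subset Y$ be the boundary of the neighborhood of $G$. It is connected and non-separating, and $b_1(Y)\geq b_1(\mathsf X)+1\geq2$. Cutting along $R$ gives a connected cobordism $Y_R$, made of two copies of $\mathsf X$ glued along $\partial\mathsf H$. By excision $H_*(\mathsf X,R;\Q)=H_*(\mathsf H,G;\Q)=0$. By duality $H_*(\mathsf X,\partial\mathsf H;\Q)=0$. Hence $H_*(Y_R,R;\Q)=0$, where $R$ now denotes one end of $Y_R$.

A non-trivial character $\vartheta$ of $Q$ is trivial on $R$ and non-trivial on $Y_R$. Then $H_0(R;\vartheta)\neq0=H_0(Y_R;\vartheta)$. Thus
\begin{equation}\label{acyclic}
H_*(Y_R,R;\vartheta)=0\quad\text{if and only if}\quad\vartheta=1.
\end{equation}

The map $\varpi$ and the intersection number with $R$ send $\tau$ to an element $\sum\tau_it^i$ of $\Z[Q][t^{\pm1}]$. We compute $\vartheta(\tau_0)$ using torsion over $\mathbb C((t))$. The cobordism $Y_R$ is built from $R$ with $l$ handles of index $1$ and $l$ handles of index $2$, for some $l$. So $Y$ is simple homotopy equivalent to a complex made of the cells $c$ of $R$, the cores of these handles, and the cells $c\times[0,1]$. Lift the cells to one copy of $Y_R$ in the infinite cyclic cover. The twisted complex is then defined over $\mathbb C[[t]]$, and
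\[\partial(c\times[0,1])=\pm(c-tf(c))+(\partial c)\times[0,1],\]
where $f$ is induced by the inclusion of the other end of $Y_R$.

Replace each $c$ by $c-tf(c)$. This change of basis has determinant $1+O(t)$. The elements $c-tf(c)$ and $c\times[0,1]$ span an acyclic subcomplex with torsion $\pm1$. The quotient complex is given by an $l\times l$ matrix $B(t)$ from degree $2$ to degree $1$, and $B(0)$ computes $H_*(Y_R,R;\vartheta)$. By Theorem~\ref{turaev},
\[\sum\vartheta(\tau_i)t^i=\pm(1+O(t))\det B(t).\]
By \eqref{acyclic}, $\vartheta(\tau_0)\neq0$ if and only if $\vartheta=1$. Therefore $\tau_0$ is a non-zero multiple of the sum of all the elements of $Q$. So the support of $\tau$ maps onto $Q$.
\end{proof}

\section{Hyperbolicity and positive entropy}\label{sec:entropy}

We now prove Theorem~\ref{main}. The link between entropy and periodic orbits is the version for flows of a theorem of Katok \cite{Kat}.

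\begin{theorem}[Lian--Young \cite{LY}, Lima--Sarig \cite{LiS}]\label{katok}
If a nowhere vanishing smooth vector field on a closed $3$-manifold has positive entropy, then its flow contains a horseshoe, and its number of periodic orbits grows exponentially. In particular, positivity of entropy is a $C^1$-open condition.
\end{theorem}

So $\{h=0\}$ is closed, and it remains to show that it has measure zero. We first assume that $M$ is irreducible. By Agol \cite{Ago} in the hyperbolic case and Przytycki--Wise \cite{PW} otherwise, a finite cover of $M$ fibers over the circle. Finite covers do not change entropy. So we may assume that $M$ is a mapping torus as in Section~\ref{sec:minors}.

Fix $e_0$ and $\varepsilon>0$ with $[e_0-\varepsilon,e_0+\varepsilon]\subset J$, and fix a metric on $M$. For each $k$, choose $j\geq k$ such that $m\geq k$ and Proposition~\ref{minors} applies. Set $d=km$. Constants may now depend on $H$, $\Omega$, $e_0$ and $\varepsilon$, but not on $k$.

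\subsection{Construction of hypersurfaces}\label{sec:hyper}

Choose a smooth triangulation of $M$ in which the fiber $S\times\{0\}$ and the vertical loops through $p$ and $p'$ are subcomplexes. After subdividing, we may take the $1$-skeleton of the cell structure of $S$ to be a subcomplex too. Lift the triangulation to the regular cover $\hat M=S_j\times\R$. Let $\hat p$ be the base point of $S_j$ and $\hat p'$ a lift of $p'$. Consider the disjoint subcomplexes
\begin{align*}
G&=(G_0\times\{0\})\cup(\{\hat p\}\times[0,k])\cup(\phi_j^kG_1\times\{k\}),\\
Z'&=(S_j\times\{-1,k+1\})\cup(\{\hat p'\}\times[-1,k+1]).
\end{align*}
Their union $Z$ has at most $C(m+k)$ simplices, whereas the slab $S_j\times[-1,k+1]$ has volume comparable to $d$.

Removing a regular neighborhood of $Z'$ from the slab leaves a handlebody $\mathsf H$ with $H_1(\mathsf H;\Z)=H_1(\hat M;\Z)=H_1(S_j;\Z)$. By Proposition~\ref{minors}, the connected graph $G\subset\mathsf H$ satisfies the hypothesis of Proposition~\ref{double}, and
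\begin{equation}\label{sizeQ}
\liminf_{k\to\infty}\frac1d\log|Q|\geq v.
\end{equation}

\begin{lemma}\label{chi}
There are a ball $B\subset M$, independent of $k$, and smooth functions $\chi:\hat M\to[0,1]$ such that
\begin{enumerate}
\item the derivatives of $\chi$ of each order are bounded independently of $k$, and $|d\chi|\geq1/C$ where $\frac16\leq\chi\leq\frac56$;
\item $\{\chi\geq s\}$ is a regular neighborhood of $Z$ for $\frac16\leq s\leq\frac56$;
\item $\chi$ vanishes at distance at least $C$ from $Z$, and near the preimage of $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\chi_0$ be the simplicial function on the barycentric subdivision that equals $1$ at the vertices in $Z$ and $0$ at the others. Its superlevel sets at values in $(0,1)$ are regular neighborhoods of $Z$. At a point where $0<\chi_0<1$, choose a vector tangent to the open simplex through that point along which $\chi_0$ increases. Near the point, $\chi_0$ increases along this vector in every adjacent simplex. A partition of unity gives a smooth vector field along which $\chi_0$ increases at a definite rate on $\{\frac1{20}\leq\chi_0\leq\frac{19}{20}\}$. Only finitely many local configurations occur, so this can be done with uniform bounds.

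Mollifying $\chi_0$ at a fixed small scale preserves this property, and moves the level sets by an isotopy along the vector field. Finally, compose with a fixed non-decreasing function that vanishes on $[0,\frac1{10}]$ and is the identity on $[\frac17,1]$. Take for $B$ a small ball around the barycenter of a $3$-simplex.
\end{proof}

On $S_j\times[-1,k+1]\times J$, equipped with the lift of $\Omega$, consider the Hamiltonian
\[K(x,e)=\chi(x)+\Big(\frac{e-e_0}\varepsilon\Big)^2.\]
For $s\in[\frac15,\frac45]$, the level $Y_s=\{K=s\}$ is the double of the part of the slab where $\chi\leq s$. So it is diffeomorphic to the manifold $Y$ of Proposition~\ref{double}. Away from the support of $\chi$, it covers parts of the two levels of $H$ with energies
\[e_\pm(s)=e_0\pm\varepsilon\sqrt s.\]
There its flow is that of $H$ multiplied by the constant $\pm2\sqrt s/\varepsilon$.

By Lemma~\ref{chi}, the derivatives of $K$ are bounded on these levels and $|dK|\geq1/C$. So the flow of $\nabla K/|\nabla K|^2$ identifies $K^{-1}[\frac14,\frac34]$ with $Y\times[\frac14,\frac34]$, with uniform bounds. This region lies in $(S_j\setminus\{\hat p'\})\times\R\times J$, whose second cohomology vanishes. Hence $\Omega$ is exact on it, whether or not it is exact on $U$. After an affine change of the parameter, we obtain collars with geometric bounds independent of $k$ and with volume at most $Cd$. Theorem~\ref{orbits} then concerns the values $s\in[\frac38,\frac58]$.

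\subsection{Counting homology classes}

Consider the sums $\sum n_i[\gamma_i]$, where the $\gamma_i$ are periodic orbits on $Y_s$ and $\sum|n_i|T_i\leq Ld$. Let $\mathcal N_k(s,L)$ be the number of classes in $H_1(\hat M;\Z)$ that are projections of such sums.

\begin{lemma}\label{lower}
For almost every $s\in[\frac38,\frac58]$ there is $L>0$ such that
\[\limsup_{k\to\infty}\frac1d\log\mathcal N_k(s,L)\geq v.\]
\end{lemma}

\begin{proof}
By Proposition~\ref{double} and \eqref{twist}, there are $|Q|$ spin$^c$ structures on $Y$ with $SW\neq0$ whose classes $\Gamma(\s)$ have distinct images in $H_1(\hat M;\Z)$. This group is torsion-free, so at most one of them has torsion $c_1$. Theorem~\ref{orbits} applies to the others.

Let $\ell_k$ be the average of the resulting functions $\ell$, divided by $d$. Then $\int\ell_k\leq C$. By Fatou's lemma, $\liminf_k\ell_k(s)$ is finite for almost every $s$. For such an $s$, choose $L$ with $\ell_k(s)\leq L/2$ for infinitely many $k$. For these $k$, at least half of the spin$^c$ structures have $\ell(s)\leq Ld$. So $\mathcal N_k(s,L)\geq(|Q|-1)/2$, and we conclude by \eqref{sizeQ}.
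\end{proof}

\begin{lemma}\label{upper}
For all $s\in[\frac38,\frac58]$ and $L>0$,
\[\limsup_{k\to\infty}\frac1d\log\mathcal N_k(s,L)\leq CL\max\big(h(e_+(s)),h(e_-(s))\big).\]
\end{lemma}

\begin{proof}
Fix a bounded fundamental domain $\mathcal D$ for $\pi_1(M)$ in the universal cover, and a point $x_0\in\mathcal D$. View the flow at energy $e$ as a flow on $M$. Let $n_e(R)$ be the number of $b\in\pi_1(M)$ such that a lifted orbit goes from $\mathcal D$ to $b\mathcal D$ in some time $t$ with $|t|\leq R$. As in Manning's argument \cite{Man},
\begin{equation}\label{manning}
\limsup_{R\to\infty}\frac1R\log n_e(R)\leq h(e).
\end{equation}
Indeed, take an $(R,\delta)$-spanning set, with $\delta$ less than the injectivity radius. Each forward orbit starting in $\mathcal D$ stays $\delta$-close, up to time $R$, to the orbit of a lift of a point of this set. Each point has boundedly many lifts near $\mathcal D$, and each of their orbit segments passes near $O(R+1)$ translates of $\mathcal D$. Negative times give the inverse elements.

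Fix $R$, and regard a sum $\sum n_i[\gamma_i]$ as a collection of loops of durations $|n_i|T_i$. Their projections to $\hat M$ have speed at most $C$. The subgroups $\Pi_j$ are normal in $\pi_1(M)$ and decrease to the trivial group, so the injectivity radius of $\hat M$ tends to infinity with $k$. For large $k$, the loops of duration less than $R$ therefore project to contractible loops, and we discard them. Cut the others into arcs of duration between $R$ and $2R$. There are at most $Ld/R$ arcs.

If the projection of an arc has a lift going from $a\mathcal D$ to $ab\mathcal D$, give the arc the \emph{label} $(\Pi_ja,b)$. To each label associate a path in $\hat M$, the image of a path from $ax_0$ to $abx_0$. Each projected loop is homotopic to the concatenation of the paths of its labels. So the class in $H_1(\hat M;\Z)$ depends only on the multiset of labels.

We count the possible labels. An arc whose projection meets the support of $\chi$ stays within a distance of $Z$ that depends only on $R$. Such arcs have at most $C_R(m+k)$ labels, where $C_R$ is independent of $k$. This is at most $d$ for large $k$. Any other arc covers an orbit segment of $H$ at energy $e_\pm(s)$, of duration at most $CR$. There are at most $Cd$ choices for its coset $\Pi_ja$. So the total number of labels is at most $Cd\,n(R)$, where $n(R)=n_{e_+(s)}(CR)+n_{e_-(s)}(CR)$.

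The number of multisets of size at most $x$ in a set of size at most $y$ is at most $(3(1+y/x))^x$. Hence
\[\limsup_{k\to\infty}\frac1d\log\mathcal N_k(s,L)\leq\frac LR\log\Big(3+\frac{CR\,n(R)}L\Big).\]
Let $R\to\infty$ and use \eqref{manning}.
\end{proof}

\subsection{End of the proofs}

\begin{proof}[Proof of Theorem~\ref{main} for irreducible $M$]
Since $v>0$, Lemmas~\ref{lower} and~\ref{upper} show that, for all $e_0\in J$ and all small $\varepsilon$,
\[\max\big(h(e_0+t),h(e_0-t)\big)>0\quad\text{for almost every }t\in\big[\varepsilon\sqrt{3/8},\ \varepsilon\sqrt{5/8}\,\big].\]
Suppose that $\{h=0\}$ has positive measure, and let $e_0$ be a Lebesgue density point of this set. For small $\varepsilon$, each of the conditions $h(e_0+t)=0$ and $h(e_0-t)=0$ holds on more than half of the above interval. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} for exact $\Omega$]
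Write $M=M_0\#M_1$, where $M_0$ is irreducible and not a graph manifold. Pull back a finite cover of $M_0$ by the map $M\to M_0$ that collapses $M_1$. This replaces $M_1$ by a connected sum of copies of itself, and allows us to assume that $M_0$ is fibered.

Carry out Section~\ref{sec:hyper} for $M_0$, with the connected sum performed inside the ball $B$ of Lemma~\ref{chi}. Then $\chi$ extends by zero to the induced cover of $M$. The levels of $K$ become $Y\#Y'$, where $Y'$ is a connected sum of copies of $M_1$ with both orientations. The form $\Omega$ is exact by assumption. So we again have collars with uniform geometric bounds and volume at most $Cd$.

Fix a spin$^c$ structure $\s'$ on $Y'$ with torsion $c_1$. We claim that $HM(Y\#Y',\s\#\s')\neq0$ whenever $c_1(\s)$ is not torsion and $HM(Y,\s)\neq0$. By \cite{KLT} and \cite[Theorem 31.1.1]{KM}, the ``to'' version of monopole Floer homology, which is $HM$ in the non-torsion case, is isomorphic to the Heegaard Floer group $HF^+$ in each spin$^c$ structure. It is non-zero for $(Y',\s')$ by \cite[Section 35.1]{KM}. The group $HF^+$ vanishes if and only if $\widehat{HF}$ does, and over a field $\widehat{HF}$ of a connected sum is the tensor product of the groups of the summands \cite[Propositions 2.1 and 6.1]{OS}. This proves the claim.

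So Lemma~\ref{lower} holds, using the structures $\s\#\s'$ and projecting classes to the cover of $M_0$. Lemma~\ref{upper} holds with the same proof, applied to the images of orbits under the collapsing map. The density argument is unchanged.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Let $\theta$ be the $1$-form dual to $X$. The closed form $*\theta+d(t\theta)$ is symplectic on $M\times(-\varepsilon,\varepsilon)$ for small $\varepsilon$. On the level $t$, the Hamiltonian vector field of the function $t$ is a nowhere zero multiple of $X_t=X+t\curl X$. Positivity of entropy is invariant under time changes of flows without fixed points. So (1) follows from Theorems~\ref{main} and~\ref{katok}.

If $X$ is a steady Euler flow, then $X\times\curl X=\nabla b$ for some function $b$, which is a first integral of every $X_t$. Choose a small $t$ for which $X_t$ has a horseshoe. The form $db$ is invariant and annihilates $X_t$, so it vanishes along every hyperbolic periodic orbit of $X_t$. Hence it vanishes on the horseshoe. There $\curl X$ is parallel to $X$, so the horseshoe is invariant under $X$, and the two flows on it differ by a time change. Thus $X$ has positive entropy.
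\end{proof}

\end{document}
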